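# Weyl's law and the Poisson relation for sub-Laplacians

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the pointwise Weyl law with Hörmander's remainder for sub-Laplacians on closed manifolds in two cases: the distribution has constant Levi rank, or it is locally that of a Carnot group. This covers contact and quasi-contact structures in all dimensions, fat distributions, and Engel structures, with arbitrary metrics. For analytic distributions of constant Levi rank we prove the Poisson relation for all times, in the presence of abnormal extremals. We also show that the Poisson relation is false for smooth distributions: the wave trace can be singular on a whole interval containing no length of a closed geodesic.

## 1. Introduction

Let $M$ be a closed connected $n$-manifold with a smooth positive density. Let $D\subsetneq TM$ be a bracket-generating subbundle with a smooth metric. Choose sections $X_1,\dots,X_m$ of $D$ with $\sum\langle X_j,v\rangle^2=|v|^2$ for $v\in D$. The map $v\mapsto(\langle X_j,v\rangle)_j$ identifies $D_x$ with a subspace of $\mathbb R^m$.

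The sub-Laplacian $\Delta=\sum X_j^*X_j$ has orthonormal eigenfunctions $\phi_j$ with eigenvalues $\lambda_j^2$. Its wave trace is
$$W(t)=\sum_j\cos(t\lambda_j).$$

For Riemannian Laplacians, the singularity of $W$ at $0$ gives the Weyl law with remainder $O(\lambda^{n-1})$ [Hö]. The other singularities lie at lengths of closed geodesics. This is the *Poisson relation*, which the trace formula makes quantitative [CdV1, Ch, DG]. Salvai [Sal] computed the length spectrum of the sub-Riemannian structures given by screw motions and raised the question of a trace formula. His structures have closed abnormal geodesics, which are the main difficulty in the general problem.

### Previous results

To our knowledge, the best results are the following.

* Métivier [Mét] found the leading term of the Weyl law for equiregular structures. Heat trace expansions and singular structures are treated in [CHT].
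* Melrose [Me1] obtained Hörmander's remainder and the trace formula for contact structures in dimension three. See also [CdV2].
* Savale [Sav] obtained Hörmander's remainder for quasi-contact structures in dimension four, with an improvement when closed characteristics have measure zero. He proved the Poisson relation only for times below the length of the shortest closed characteristic.
* Letrouit [Le], following [Me2], located the singularities of the off-diagonal wave kernel in general, for times below the length of the shortest abnormal curve joining the two points.
* Exact formulas are known in some locally homogeneous cases, for example [Ba].

### Definitions

Put $p_j(x,\xi)=\xi(X_j)$ and $p=\sum p_j^2$. Let $\alpha=\xi\cdot dx$ and $\omega=d\alpha$. Write $\vec f$ for the Hamiltonian field of $f$, so that $\iota_{\vec f}\,\omega=-df$ and $\{f,f'\}=\vec f f'$. Let $\mathcal L_{\rm nor}$ be the set of positive periods of $\vec p/2$ on $\{p=1\}$. These are the lengths of the closed normal geodesics, including iterates.

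Let $\Sigma=D^\perp\setminus0$. We say that $D$ has *constant Levi rank* if the form $(X,Y)\mapsto\xi([X,Y])$ on $D_x$ has the same nonzero rank for all $(x,\xi)\in\Sigma$. Such a distribution has step two. Examples are contact, quasi-contact and fat distributions, and all step-two distributions of rank three.

In this case let $E=\operatorname{span}(\vec p_j)$ be the symplectic orthogonal of $T\Sigma$. Projection to $M$ identifies $E$ with $D$, and identifies $K=E\cap T\Sigma$ with the kernel of the Levi form. Since $K=\ker(\omega|_\Sigma)$, it is tangent to a foliation of $\Sigma$. The curves in the leaves are the abnormal extremals. Each leaf inherits a Riemannian metric from $D$. Let $\mathcal L_{\rm abn}$ be the set of lengths of nonconstant closed geodesics of the leaves, including iterates, and put
$$\mathcal L=\mathcal L_{\rm nor}\cup\mathcal L_{\rm abn}.$$

The form $\alpha|_\Sigma$ is basic: in transverse coordinates $w$ it reads $\alpha(w)\cdot dw$. The holonomy germ $\psi$ of a loop in a leaf, based at $w=0$, preserves this form. We use the following condition.

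**(Ł)** For each $T$ there is $\theta\in(0,1]$ such that the holonomy of every leaf loop of length at most $T$ satisfies
$$\alpha(w)\cdot(\psi(w)-w)=O(|\psi(w)-w|^{1+\theta})\qquad(w\to0).$$

This is trivial when $K=0$. It holds whenever $(M,D)$ is real analytic (Lemma 4.2); the metric and density need only be smooth.

### Results

Let $Q$ be the Hausdorff dimension of $M$, and write $\hat\vartheta(y)=\int\vartheta(t)e^{-ity}dt$.

**Theorem A.** *Assume that (i) $D$ has constant Levi rank, or (ii) $D$ is locally diffeomorphic to the horizontal distribution of a Carnot group. Then $0$ is an isolated singularity of $W$. Moreover, with $c(x)>0$ and uniformly in $x$,*
$$\sum_{\lambda_j\le\lambda}|\phi_j(x)|^2=c(x)\lambda^Q+O(\lambda^{Q-1}).$$

The metric in (ii) is arbitrary, so all Engel structures are included.

**Theorem B.** *Assume that $D$ has constant Levi rank and satisfies (Ł). Then $\mathcal L$ is closed in $\mathbb R$, and*
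$$\operatorname{sing\,supp}W\subset\{0\}\cup\pm\mathcal L .$$
*Suppose also that $T\in\mathcal L_{\rm nor}\setminus\mathcal L_{\rm abn}$ and that the orbits $\gamma$ of period $T$ are nondegenerate. Then there are finitely many of them, and for smooth $\vartheta$ supported near $T$,*
$$\sum_j\hat\vartheta(\lambda_j-\lambda)=e^{iT\lambda}\vartheta(T)\sum_\gamma\frac{i^{m_\gamma}T_\gamma^\#}{|\det(1-\mathcal P_\gamma)|^{1/2}}+O(\lambda^{-1}).\tag{1.1}$$
*Here $T^\#_\gamma$ is the primitive period, $\mathcal P_\gamma$ the linearized Poincaré map, and $m_\gamma$ a Maslov index.*

**Theorem C.** *There are a smooth quasi-contact structure on a closed $4$-manifold and a number $\ell>0$ such that*
$$\mathcal L\cap(\ell,2\ell)=\emptyset,\qquad[\ell,2\ell]\subset\operatorname{sing\,supp}W .$$

Thus Savale's restriction on the time can be removed for analytic distributions, but not for smooth ones. We do not compute the singularities at abnormal lengths, and we do not claim that the exponent $Q-1$ is optimal.

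**Corollary D.** *Consider Salvai's structure of pitch $\nu$ on the frame bundle of a closed oriented $3$-manifold of constant curvature $k\neq\nu^2$. Then $\#\{\lambda_j\le\lambda\}=c\lambda^9+O(\lambda^8)$, and every singularity of $W$ is an integer multiple of the length of a periodic sub-Riemannian geodesic.*

For $k=0,-1$ these lengths are computed in [Sal] from the complex length spectrum.

*Proof.* The distribution is left invariant, hence analytic. It is spanned by the screw motions $D_u$, $u\in\mathbb R^3$. If $R_u$ are the infinitesimal rotations, then
$$[D_u,D_v]=2\nu D_{u\times v}+(k-\nu^2)R_{u\times v},\qquad[D_u,R_v]=D_{u\times v}.$$
For $\xi\in\Sigma$ write $\xi(R_u)=\langle a,u\rangle$. The Levi form has rank two and kernel $\mathbb RD_a$, and $a$ is constant along the leaf. So the leaf projects to an orbit of $\exp(tD_a)$. This orbit has a normal lift which is constant in the left trivialization, given by $\xi(D_u)=\langle a,u\rangle$ and $\xi(R_u)=0$. Hence $\mathcal L_{\rm abn}\subset\mathcal L_{\rm nor}$, and Theorems A and B apply with $Q=9$. ∎

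### Method

A unit-speed geodesic whose covector has large size $\mu$ moves along a leaf while rotating rapidly. The rotation causes a drift of size $1/\mu$ on which $\alpha$ is positive. Only holonomy can cancel this drift, and (Ł) prevents that. We turn this monotonicity into an operator estimate, without constructing a parametrix near $\Sigma$. The commutator technique comes from Mourre [Mo] and Hunziker–Sigal–Soffer [HSS]. We use standard semiclassical calculus [Zw] and finite propagation speed for $\cos(t\sqrt\Delta)$ [Me2].

## 2. Propagation estimates

### 2.1 Conventions

Fix $\eta\in(0,1]$. We work along sequences of parameters
$$h\to0,\qquad1\le\mu\le h^{-C},\qquad h\le\varepsilon\le h^\eta,\qquad\hbar=h/\mu .$$
Here $1/h$ is the time frequency, $1/\hbar$ the spatial frequency, and $h/\varepsilon$ the time scale. *Negligible* means $O(h^\infty)$. Put
$$P_j=-ihX_j,\qquad H=h^2\Delta=\sum P_j^*P_j,\qquad\chi_h=\chi\big(h^{-\eta/2}(H-1)\big),$$
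where $\chi\in C_c^\infty(\mathbb R)$ may change between occurrences.

Let $\operatorname{Op}$ be an $\hbar$-quantization taking real symbols to self-adjoint operators. Let $\Psi$ be the class of compactly microlocalized $\hbar$-pseudodifferential operators, and $\operatorname{WF}$ the $\hbar$-wave front set. The operator $P_j/\mu$ has principal symbol $p_j$. Initial data are always compactly microlocalized in $T^*M\setminus0$.

The Rothschild–Stein estimate [RS] gives
$$\|P_{j_1}\cdots P_{j_l}u\|\le C\|(1+H)^ku\|\qquad(l\le2k).\tag{2.1}$$
Let $\mathcal E$ be the algebra generated by $\Psi$, the smooth functions, and the $P_j$. A *state* is a sequence $u$ with $\|H^ku\|=O(1)$ for all $k\geq 0$. Splitting the spectrum of $H$ at a small negative power of $h$ and using (2.1), we get
$$\|Gu\|\le Ch^{-\eta/8}\|u\|+O(h^\infty)\qquad(G\in\mathcal E,\ u\text{ a state}).\tag{2.2}$$

Take a Riemannian Laplacian $\Delta_0$ and a dyadic partition
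$$1=\beta_0(h^2\Delta_0)+\sum_{\mu=1,2,4,\dots}\beta_\hbar,\qquad\beta_\hbar=\beta(\hbar^2\Delta_0)\in\Psi,\tag{2.3}$$
with $\beta\in C_c^\infty(0,\infty)$ and $\operatorname{supp}\beta_0$ small. After multiplication by $\chi_h$, the first term is negligible by ellipticity of $H-1$. By (2.1), so is the sum over $\mu>h^{-C}$ for large $C$. In step two any $C>1$ will do.

If $\mu\to\infty$, then $\operatorname{WF}(\chi_hu)\subset p^{-1}(0)$. Indeed, $\hbar^2(\Delta-\lambda_j^2)$ is elliptic elsewhere, uniformly for the polynomially many eigenvalues involved.

### 2.2 Slow observables

An *observable* is an operator $F=\kappa\operatorname{Op}(f)+\text{const}$, where $1\le\kappa\le\varepsilon/\hbar$ and $f$ is real and bounded in $C_c^\infty(T^*M)$. It is *slow* on an open set $U$ if $\kappa=1$, or if
$$\{p_j,f\}=\sum_kc_{jk}p_k\quad\text{on }U\tag{2.4}$$
with $c_{jk}$ bounded in $C^\infty(U)$. In these two cases put, respectively,
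$$L_j=\frac h\varepsilon\operatorname{Op}(\{p_j,f\}),\qquad L_j=\frac{\hbar\kappa}\varepsilon\sum_k\operatorname{Op}(c_{jk})P_k .$$
Then $\frac i\varepsilon[P_j,F]\in L_j+h\Psi$ microlocally on $U$. Also $[F,\Psi]\subset\varepsilon\Psi$. Hence, microlocally on $U$, and globally if $\kappa=1$,
$$\operatorname{ad}_F^{\,j}\mathcal E\subset\varepsilon^j\mathcal E,\tag{2.5}$$
and the degree in the $P_k$ does not increase.

A *cutoff* is a smooth function $g$ with $g'\in C_c^\infty(\mathbb R)$. For a closed set $I$, we say that **$F\in I$ on $u$** if $g(F)u$ is negligible for every cutoff supported in $\mathbb R\setminus I$.

Let $G$ be an observable or an element of $\mathcal E$. Whether or not $F$ is slow, $\|\operatorname{ad}_F^NG\|=O(\varepsilon^Nh^{-C})$ for $N\ge1$, with $C$ independent of $N$. Taylor expansion of $e^{isF}Ge^{-isF}$ and Fourier inversion give
$$g(F)G=\sum_{j<N}\frac1{j!}(\operatorname{ad}_F^{\,j}G)\,g^{(j)}(F)+O(\varepsilon^Nh^{-C}).\tag{2.6}$$
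We use the following consequences of these expansions and their adjoints.

* Operators in $\Psi$ preserve the relation $F\in I$.
* The operators $g(F)$, and $e^{isF}$ for $|s|\le h^{-3\eta/4}$, do not enlarge wave front sets. By (2.5), they take a state $u$ to a state if $F$ is slow near $\operatorname{WF}(u)$.
* By Duhamel's formula, the relation "$F\in I$ on $u$" depends only on the symbol of $F$ near $\operatorname{WF}(u)$.

For $\kappa=1$ and fixed $f$, the usual functional calculus shows that $\operatorname{Op}(f)\in I$ on $u$ means $f(\operatorname{WF}(u))\subset I$.

**Lemma 2.1.** *Let $\|u\|=O(1)$, let $F$ be slow near $\operatorname{WF}(u)$, and suppose $F\in I$ on $u$.*

*(a) The sequence $\chi_hu$ is a state, $\operatorname{WF}(\chi_hu)\subset\operatorname{WF}(u)$, and $F\in I$ on $\chi_hu$.*

*(b) Suppose $u$ is a state, $S$ is slow near $\operatorname{WF}(u)$, and at least one of $F,S$ lies in $\mathcal E$. Then $F\in I$ on $k(S)u$ for every $k\in C_c^\infty+\mathbb R$.*

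*Proof.* Let $g$ range over cutoffs supported outside $I$.

(a) By the Helffer–Sjöstrand formula it suffices to prove the two localization statements for $v=(H-\zeta)^{-1}u$, uniformly for $|\zeta|\le2$ and $|\operatorname{Im}\zeta|\ge h^{3\eta/4}$. We have
$$(H-\zeta)g(F)v=g(F)u-[g(F),H]v.$$
If $F$ is slow near $\operatorname{WF}(v)$, then (2.1), (2.5) and (2.6) give
$$\|(1+H)g(F)v\|\le Ch^{\eta/4}\sum_{1\le j<N}\|(1+H)g^{(j)}(F)v\|+O(\varepsilon^Nh^{-C}).$$
These norms are polynomially bounded. Iterating for all $g$ simultaneously shows that they are negligible. Apply this first to observables with $\kappa=1$, which gives $\operatorname{WF}(v)\subset\operatorname{WF}(u)$. Then apply it to $F$.

(b) Put $u(s)=e^{isS}u$ for $|s|\le h^{-3\eta/4}$. The hypothesis gives $\operatorname{ad}_F^{\,j}S\in\varepsilon^j\mathcal E$ microlocally for $j\ge1$. By (2.2) and (2.6),
$$\|(\partial_s-iS)g(F)u(s)\|\le Ch^{7\eta/8}\sum_{1\le j<N}\|g^{(j)}(F)u(s)\|+O(\varepsilon^Nh^{-C}).$$
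Integration in $s$ leaves a gain of $h^{\eta/8}$. By iteration, $g(F)u(s)$ is negligible. Fourier inversion of $k$ finishes the proof. ∎

Define the *speed* of $F$ on a unit vector $v$ to be
$$\operatorname{Re}\sum_j\langle L_jv,P_jv\rangle.$$

Let $u(s)=e^{-isH/2\varepsilon}\chi_hu_0$ for $0\le s\le s_0$, with $\|u_0\|=O(1)$. Given $F$ and $c\in\mathbb R$, a *test sequence* is a sequence of unit vectors $v$, defined along a subsequence of the parameters, such that:

* $\|(H-1)v\|\to0$;
* $v$ is a polynomially bounded multiple of $k(F-cs)\chi_hu(s)$, for some $k,\chi\in C_c^\infty$ and some sequence of times $s$.

A test sequence satisfies $\sum\|P_jv\|^2\to1$. It inherits the wave front bounds of $u(s)$ and the localizations preserved in Lemma 2.1.

**Lemma 2.2.** *Suppose that $\kappa=1$, or that $\operatorname{WF}(u(s))$ stays in a compact set near which $F$ is slow. Suppose that $F\le a$ on $u(0)$, and that the speed of $F$ has upper limit less than $c$ on every test sequence. Then $F\le a+cs$ on $u(s)$, uniformly in $s$.*

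*Proof.* Assume inductively that $\|k(F-cs)\chi_hu(s)\|=O(h^d)$ for all $k\in C_c^\infty(a,\infty)$ and all $\chi$. This holds for $d=0$. Fix a real $k$ and a function $\chi$. Write $u$ for $\chi_hu(s)$, and put $v=k(F-cs)u$.

The operator $(H-1)\chi_h$ is $h^{\eta/2}$ times another energy cutoff. Thus (2.2), (2.5) and (2.6) give $\|(H-1)v\|=O(h^{d+\eta/2})$.

Put $g(y)=\int_{-\infty}^yk^2$ and $\dot F=\frac i{2\varepsilon}[H,F]$. Expand $[H,g(F-cs)]$ by (2.6), and commute one factor $k(F-cs)$ through $\dot F$. This gives
$$\frac d{ds}\langle g(F-cs)u,u\rangle=\langle(\dot F-c)v,v\rangle+O(h^{2d+7\eta/8}).$$
Indeed, up to arbitrarily high powers of $h$, each error has the form $\varepsilon\langle Gk_1(F-cs)u,k_2(F-cs)u\rangle$, with $G\in\mathcal E$ and $k_i\in C_c^\infty(a,\infty)$. The factor $k_2$, equal to $1$ near $\operatorname{supp}k$, is inserted using (2.6).

When $\|v\|\ge h^{d+\eta/4}$, the vectors $v/\|v\|$ form test sequences. On them the expectation of $\dot F$ equals the speed up to $o(1)$. So $\langle(\dot F-c)v,v\rangle\le0$ for small $h$. Otherwise this term is $O(h^{2d+3\eta/8})$ by (2.2).

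The initial value is negligible, so integration gives $\langle g(F-cs)u,u\rangle=O(h^{2d+3\eta/8})$. The square of any cutoff supported in $(a,\infty)$ is bounded by a multiple of such a $g$. Hence $d$ improves by $3\eta/16$, and induction proves the lemma. ∎

Lower bounds follow by replacing $F$ with $-F$.

Give $T^*M\setminus0$ a dilation-invariant Riemannian metric. The fields $\vec p_j$ are bounded in it. Applying Lemma 2.2 with $\kappa=1$ to smoothed distance functions shows that **wave front sets move with bounded speed in the time $t=hs/\varepsilon$.**

We compute speeds by *freezing coefficients*: if $\operatorname{WF}(v)$ lies within distance $r$ of $z$, then
$$\|(\operatorname{Op}(b)-b(z))v\|\le(Cr+o(1))\|v\|+O(h^\infty).$$
We apply this also to the components of $Pv=(P_jv)_j$. Note that $(Pv)(x)\in D_x\otimes\mathbb C$.

### 2.3 Passing to the wave group

Let $\vartheta\in C_c^\infty(\mathbb R)$, and let $\chi=1$ near $0$. There are smooth functions $\vartheta_j$ supported in $\operatorname{supp}\vartheta$, with $\vartheta_0=\vartheta$, such that
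$$\hat\vartheta\Big(\frac{\sqrt H-1}\varepsilon\Big)=\sum_{j<N}\varepsilon^j\int\vartheta_j(s)e^{-is(H-1)/2\varepsilon}\chi_h\,ds+O\big(\varepsilon^N(1+H)^{-N}\big).\tag{2.7}$$
This is an estimate on functions of $H$. To prove it, put $y=(H-1)/2\varepsilon$ and expand $\hat\vartheta\big(2y/(1+\sqrt{1+2\varepsilon y})\big)$ in $\varepsilon$. The coefficients are sums of polynomials times derivatives of $\hat\vartheta$. Where $\chi_h\ne1$ we have $|y|\gtrsim h^{-\eta/2}$, so all terms are negligible there.

## 3. Proof of Theorem A

**Lemma 3.1.** *Assume (i) or (ii), and let $z_0\in T^*_{x_0}M\setminus0$. Near $z_0$ there are functions $a_x$, depending smoothly on $x$ near $x_0$, with these properties:*

* *$a_x$ vanishes on $T_x^*M$;*
* *$a_x$ satisfies (2.4), with coefficients smooth in all variables;*
* *for $x=x_0$ and $v\in D_{x_0}$, we have $\sum c_{jk}(z_0)v_jv_k=|v|^2$.*

*Proof.* We may work with a local orthonormal frame $X_j$.

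In case (ii), let $Z$ generate the Carnot dilations centred at $x$, and put $a_x=\xi(Z)$. Then $\{p_j,a_x\}=\xi([X_j,Z])$. The field $[X_j,Z]$ is a section of $D$ equal to $X_j$ at $x$, as required.

In case (i), choose coordinates $y=(y',y'')$ centred at $x$ in which
$$X_j=\partial_{y_j'}+O(|y|)\partial_{y'}+(B_jy'+O(|y|^2))\cdot\partial_{y''}.$$
Terms $C_jy''\cdot\partial_{y''}$ have been removed by the substitution $y''\mapsto y''-\sum y_j'C_jy''$. For $a_1=y'\cdot\xi'+2y''\cdot\xi''$ we obtain
$$\{p_j,a_1\}=p_j+\sum_kO(|y|)p_k+O(|y|^2).\tag{3.1}$$
If $z_0\notin\Sigma$, take $a_x=a_1$.

Suppose $z_0\in\Sigma$. Choose a linear subspace of the $y$-space complementary to the projection of $K_{z_0}$. The part of $\Sigma$ above it is a local transversal to the foliation. Let $f$ be the function which is constant on plaques and equals $a_1$ on this transversal.

By (3.1), the leafwise derivative of $a_1$ is $O(|y|^2)$. Each point is joined to the transversal by a leaf path of length $O(|y|)$. Hence $f-a_1=O(|y|^3)$ on $\Sigma$. Since $(y,\xi'')$ are coordinates on $\Sigma$, this difference extends to a function $a_2(y,\xi'')=O(|y|^3)$.

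The restriction of $d(a_1+a_2)$ to $E$ is $O(|y|^2)$ and vanishes on $K$. The Levi form has constant rank and kernel $K$. So there are smooth $b_k(y,\xi'')=O(|y|^2)$ with
$$\{p_j,a_1+a_2\}+\sum_kb_k\{p_j,p_k\}=0\quad\text{on }\Sigma .$$
Put $a_x=a_1+a_2+\sum b_kp_k$. Then $\{p_j,a_x\}-p_j$ vanishes on $\Sigma$. Formula (3.1) still holds for $a_x$, so this function has zero differential at $z_0$ when $x=x_0$. All choices can be made smoothly in $x$. ∎

**Proposition 3.2.** *There is $T_0\in(0,1]$ with the following property. For every $\eta\in(0,1)$ and every smooth $\vartheta$ supported in $\{\frac14\le|s|\le1\}$,*
$$\sum_j\hat\vartheta(\ell(\lambda_j-\lambda))|\phi_j(x)|^2=O(\lambda^{-\infty}),$$
*uniformly for $x\in M$ and $\lambda^{\eta-1}\le\ell\le T_0$.*

*Proof.* Put $h=1/\lambda$ and $\varepsilon=h/\ell$. By (2.7), (2.3), complex conjugation and a finite microlocal partition, it suffices to show that
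$$u(s)=e^{-isH/2\varepsilon}\chi_h\,\hbar^{n/2}B\delta_x$$
is negligible at $x$ for $\frac14\le s\le1$. Here $B\in\Psi$ is microsupported in a small neighbourhood of a point $z_0$.

Cut off $a_x$ to have compact support, and put $F=(\varepsilon/\hbar)\operatorname{Op}(a_x)$. Since $a_x$ vanishes on $T_x^*M$, we have $\operatorname{Op}(a_x)\Psi\delta_x\subset\hbar\Psi\delta_x$. Thus, for every $B'\in\Psi$,
$$\|F^N\hbar^{n/2}B'\delta_x\|=O(\varepsilon^N).$$
In particular, $F\in\{0\}$ on $\hbar^{n/2}B'\delta_x$.

If $T_0$ and the partition are small enough, independently of $\eta$, then $\operatorname{WF}(u(s))$ stays close to $z_0$. By Lemma 3.1 and freezing coefficients, the speed of $F$ on test sequences is then at least $3/4$. Lemmas 2.1 and 2.2 give $F\ge s/2$ on $u(s)$.

So $\langle u(s),B'\delta_x\rangle$ is negligible. Take $B'$ equal to the identity near $\operatorname{WF}(u(s))$. All Sobolev norms of $u(s)$ are polynomially bounded, so $u(s)(x)$ is negligible. ∎

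Taking $\ell$ fixed shows that $W$ is smooth on $0<|t|<T_0$.

For shorter times we use the nilpotent approximation, as in [Mét, CHT]. Put $k_x(t)=\sum\cos(t\lambda_j)|\phi_j(x)|^2$. Let $k_x^0$ be the corresponding distribution on the tangent Carnot group. By homogeneity, the spectral function of that group is $c(x)\lambda^Q$ with $c(x)>0$.

**Lemma 3.3.** *There is an integer $m_0$ such that, for $\vartheta\in C_c^\infty(-1,1)$ and uniformly in $x$,*
$$\ell^Q\int k_x(\ell t)\vartheta(t)\,dt=\langle k_x^0,\vartheta\rangle+O(\ell^2\|\vartheta\|_{C^{m_0}})\qquad(\ell\to0^+).$$

*Proof.* The distribution is equiregular. Choose privileged coordinates depending smoothly on $x$, locally in $x$, with dilations $\delta_\ell$ [Be]. The fields $\ell\delta_\ell^*X_j$ and the rescaled densities extend smoothly through $\ell=0$, for both signs of $\ell$. They satisfy the bracket condition uniformly on compact sets.

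Modify these data outside a large ball to obtain a smooth family of sub-Laplacians $\Delta^\ell$ on a torus, with uniform subelliptic estimates. Let $\delta$ be the Dirac mass at the origin, and put
$$v^\ell_\vartheta=\int\vartheta(t)\cos(t\sqrt{\Delta^\ell})\,\delta\,dt.$$
By finite propagation speed, $v_\vartheta^\ell(0)=|\ell|^Q\int k_x(\ell t)\vartheta(t)dt$ for $\ell\ne0$, and $v^0_\vartheta(0)=\langle k_x^0,\vartheta\rangle$. This function of $\ell$ is even.

The subelliptic estimates show that the wave groups act on Sobolev spaces with uniformly bounded loss. By Duhamel's formula, $v_\vartheta^\ell$ is $C^2$ in $\ell$ with values in some fixed $H^{-s}$, with norm at most $C\|\vartheta\|_{C^0}$. Moreover,
$$v_\vartheta^\ell=(1+\Delta^\ell)^{-N}v^\ell_{(1-\partial_t^2)^N\vartheta}.$$
Each resolvent gains a fixed positive number of derivatives, and each $\ell$-derivative loses at most two. For large $N$, therefore, $(1+\Delta^\ell)^{-N}:H^{-s}\to C^0$ is $C^2$ in $\ell$. Taylor's formula and evenness prove the lemma. ∎

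*End of the proof of Theorem A.* Extend $N_x(\lambda)=\sum_{\lambda_j\le\lambda}|\phi_j(x)|^2$ to an odd function. Let $\rho$ be even, with $\hat\rho\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$. Put $\rho_\ell=\ell\rho(\ell\,\cdot)$. Then
$$N_x*\rho_\ell(\lambda)=\int k_x(\ell t)\hat\rho(t)\frac{\sin(\ell\lambda t)}{\pi t}\,dt .$$
Take $\eta=1/(m_0+2)$ and $\ell\asymp\lambda^{\eta-1}$. The positive moments of $\rho$ vanish, so Lemma 3.3 gives
$$N_x*\rho_\ell(\lambda)=c(x)\lambda^Q+O(\ell^{2-Q}(\ell\lambda)^{m_0+1})=c(x)\lambda^Q+O(\lambda^{Q-1}).$$

Apply Proposition 3.2 to $\vartheta(s)=(\hat\rho(s)-\hat\rho(2s))/(2\pi is)$. It shows that $N_x*(\rho_\ell-\rho_{\ell/2})(\lambda)=O(\lambda^{-\infty})$ for $\lambda^{\eta-1}\le\ell\le T_0$; the terms coming from $-\lambda_j$ are trivially negligible. Summing over dyadic $\ell$ gives
$$N_x*\rho_{T_0}(\lambda)=c(x)\lambda^Q+O(\lambda^{Q-1}).$$

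Choose a positive Schwartz function $\tilde\rho$ of integral one whose Fourier transform is supported in $[-T_0/2,T_0/2]$. Since $\tilde\rho=\tilde\rho*\rho_{T_0}$, the same asymptotic formula holds for $N_x*\tilde\rho$. Taking differences and using monotonicity gives $N_x(\lambda+1)-N_x(\lambda)=O(\lambda^{Q-1})$. Hence $N_x-N_x*\tilde\rho=O(\lambda^{Q-1})$. ∎

## 4. Geometry near $\Sigma$

In this section and the next, $D$ has constant Levi rank. Let $\Pi(z)$ be the orthogonal projection of $\mathbb R^m$ onto $K_z$, and put $Y_j=\Pi\vec p_j$.

Near $\Sigma$, condition (2.4) says that $\vec f$ is tangent to $\Sigma$. For such $f$, and for $z\in\Sigma$ and $v\in D$, put
$$c_f(v)=\sum c_{jk}(z)v_jv_k.$$
This is the quadratic part of $\frac12\{p,f\}$ in the normal variables $v_j=p_j$.

**Lemma 4.1.** *There are a smooth retraction $\pi$ of a neighbourhood of $\Sigma$ onto $\Sigma$, and a function $q$ vanishing to second order on $\Sigma$, with the following properties.*

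*(a) $d\pi|_E=\Pi$. In particular, $f\circ\pi$ satisfies (2.4) if $f$ is constant on plaques.*

*(b) If moreover $df=\alpha|_{T\Sigma}$ at $z$, then $a=f\circ\pi+q$ satisfies $da=\alpha$ at $z$, and there*
$$c_a(v)=\tfrac12|v-\Pi v|^2 .$$

*(c) The functions $\sigma_j=\sum_k(\Pi_{jk}\circ\pi)p_k$ satisfy (2.4). The leafwise geodesic flow $\Phi^t$ on $K$ is given by $\dot z=v$ and $\dot v_j=c_{\sigma_j}(v)$.*

*Proof.* Let $E'$ be the orthogonal complement of $K$ in $E$. The form $\alpha$ vanishes on $E$ and is nonzero on $T\Sigma$. So $T\Sigma$ has a complement $\mathcal N$ with $E'\subset\mathcal N\subset\ker\alpha$. Choose $\pi$ with $\ker d\pi=\mathcal N$ along $\Sigma$. This proves (a).

For (b), note that $d(f\circ\pi)=\alpha$ along the whole plaque through $z$. Hence the field
$$\Lambda=\xi\cdot\partial_\xi+\overrightarrow{f\circ\pi}$$
vanishes on that plaque. It is tangent to $\Sigma$, and its Lie derivative takes $\omega$ to $\omega$. Its linearization $\Theta$ at $z$ therefore kills $K$, preserves $T\Sigma$ and $E$, and satisfies
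$$\omega(\Theta u,u')+\omega(u,\Theta u')=\omega(u,u').\tag{4.1}$$

Put $B=\Theta|_E-\frac12(1-\Pi)$. Consider the form $\omega(Be,u)$, for $e\in E$ and $u\in T_zT^*M$. It vanishes when $e\in K$ or $u\in T\Sigma$. By (4.1), it is symmetric on $E\times E$. So it extends to a symmetric form on $T_zT^*M/T_z\Sigma$. The extension is unique if we require it to vanish on a fixed complement of $E'$ in $\mathcal N$.

The map $B$ does not depend on $f$. Indeed, the difference of two admissible functions is critical along the plaque, so its Hessian kills $d\pi(E)=K$. We have thus defined a smooth field of symmetric forms on the normal bundle of $\Sigma$. Let $q$ have this field as its Hessian.

Adding $\vec q$ to $\Lambda$ changes $\Theta|_E$ to $\frac12(1-\Pi)$. By (4.1), $\Theta$ then acts as $\frac12(1+\Pi)$ on the normal variables $v$. The quadratic part of $\Lambda p=2p-\{p,a\}$ is therefore $|v|^2+|\Pi v|^2$. This proves (b).

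For (c), we have $\vec\sigma_j=Y_j$ on $\Sigma$. The flow of $\vec\sigma_j$ preserves $\Sigma$, $E$ and $K$. The quadratic part of $p$ is the dual metric on the normal bundle, which $\omega$ identifies with $E^*$. So for $v\in K$, the quadratic part of $\frac12\{p,\sigma_j\}=-\frac12\vec\sigma_jp$ is half the Lie derivative of the leaf metric along $Y_j$. That is, $c_{\sigma_j}(v)=\langle\nabla_vY_j,v\rangle$. This is the derivative of $v_j=\langle Y_j,v\rangle$ along a leaf geodesic. ∎

**Lemma 4.2.** *If $(M,D)$ is real analytic, then (Ł) holds.*

*Proof.* Use analytic transverse coordinates. Let $S(w)$ be the integral of $\alpha$ along the segment from $w$ to $\psi(w)$. Then
$$S(w)=\alpha(w)\cdot(\psi(w)-w)+O(|\psi(w)-w|^2).$$
Since $\psi^*\alpha=\alpha$, Cartan's homotopy formula gives $|dS|\le C|\psi(w)-w|$.

The function $S$ is analytic and $S(0)=0$. Łojasiewicz's gradient inequality [Ło] gives $|S|\le C|dS|^{1+\theta}$ near $0$, for some $\theta\in(0,1]$. This proves the required inequality on a neighbourhood of $0$.

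The holonomies of uniformly close leaf loops are germs of the same map at nearby fixed points, so the same $\theta$ works for them. Modulo dilations, the Lipschitz leaf loops of speed at most $T$ on $[0,1]$ form a compact set. Hence $\theta$ can be chosen uniformly. ∎

Below, $\psi$ is oriented so that continuing $w$ around the loop gives $\psi\circ w$. We first give the classical argument, which the next section quantizes.

**Proposition 4.3.** *Assume (Ł). Suppose that a sequence of periodic orbits in $\{p=1\}$ leaves every compact set, and that their periods $t$ converge to $T\ge0$. Then $T\in\mathcal L_{\rm abn}$. Consequently $\mathcal L$ is closed in $\mathbb R$.*

*Proof.* Divide each orbit by the norm $\mu\to\infty$ of its initial covector. The resulting curve $z(s)$ satisfies $\dot z=\sum v_j\vec p_j$, where $v_j=\mu p_j(z)$ and $|v|=1$. It stays in a compact set, within $O(1/\mu)$ of $\Sigma$. If $f$ satisfies (2.4), then
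$$\frac d{ds}\mu f(z)=\sum c_{jk}v_jv_k.$$
So a subsequence of the curves $(\pi z,\mu\sigma(z))$ converges uniformly to a loop in $K$. It lies over a leaf loop, whose holonomy we call $\psi$.

Put $y=w(\pi z(0))$, so that $y\to0$. Continue $w\circ\pi$ and $\alpha(y)\cdot(w\circ\pi-y)+q$ along the loop. By Lemma 4.1,
$$\psi(y)-y=O(1/\mu),\qquad\mu\,\alpha(y)\cdot(\psi(y)-y)=\tfrac12\int_0^t|v-\Pi v|^2ds+o(t).$$
The left side of the second identity tends to zero by (Ł). It is exactly zero if $T=0$. So the mean of $|v-\Pi v|^2$ tends to zero.

If $T>0$, Lemma 4.1(c) shows that the limit is a closed unit-speed leaf geodesic. If $T=0$, the velocity of $\pi z$ converges uniformly to a fixed unit vector, which is impossible for closed curves.

The last assertion follows because $\vec p\neq0$ on $\{p=1\}$ and the unit sphere bundle of $K$ is compact modulo dilations. ∎

## 5. Proof of Theorem B

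Take $\eta=1$ and $\varepsilon=h$, and put $U(t)=e^{-itH/2h}$.

**Proposition 5.1.** *Assume (Ł), and let $J\subset(0,\infty)\setminus\mathcal L_{\rm abn}$ be compact. Along any sequence with $h\to0$, $\mu\to\infty$ and $t\in J$, the trace of $\beta_\hbar U(t)\chi_h$ is negligible.*

*Proof.* Call a quantity *substantial* if its size is at least $h^C$ for some $C$. Suppose the proposition fails. We pass to subsequences freely, so we may assume that the trace is substantial and that $t\to T\in J$. By §2.1, for each $\delta>0$ we eventually have $\mu\le h^{-1-\delta}$.

After an energy cutoff, all wave front sets below lie in a fixed compact set $\Omega\subset\Sigma$, because they move with bounded speed. Symbols are cut off outside a neighbourhood of the set where they are used.

Fix a large integer $N$ and put $\tau=t/N$. Constants multiplying powers of $\tau$ will be independent of $N$.

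**Step 1: one time step.** The observables $S_j=\mu\operatorname{Op}(\sigma_j)$ are slow, and
$$S_j\in\sum_k\operatorname{Op}(\Pi_{jk}\circ\pi)P_k+h\Psi\subset\mathcal E.$$
Say that $v$ is *$r$-localized at* $(z,\sigma)\in\Sigma\times\mathbb R^m$ if $\operatorname{WF}(v)$ lies in $\Sigma$ within distance $r$ of $z$, and each $S_j$ lies within $r$ of the $j$th component of $\sigma$ on $v$.

Suppose also that $\|v\|=1$ and $\|(H-1)v\|\to0$. Freezing coefficients gives, for small $h$,
$$\|\Pi(z)Pv-\sigma v\|=O(r),\qquad\|(1-\Pi(z))Pv\|^2=1-|\sigma|^2+O(r).\tag{5.1}$$
In particular, $\sigma$ is within $O(r)$ of the unit ball of $K_z$.

Let $u=\chi_hu_0$ be $O(\tau^2)$-localized at $(z,\sigma)\in K$, with $|\sigma|\le1$. Put $e=(1-|\sigma|^2)^{1/2}$. The speeds of the $S_j$ are bounded, so $U(s)u$ is $O(\tau)$-localized at $(z,\sigma)$ for $0\le s\le\tau$. By Lemma 2.1, so are its test sequences. Formula (5.1) and Lemma 4.1 now give, for smooth $b$ on $\Sigma$,
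$$\begin{aligned}\text{speed of }\operatorname{Op}(b\circ\pi)&=db(\sigma)+O(\tau),\\ \text{speed of }S_j&=c_{\sigma_j}(\sigma)+O(e+\tau^{1/2}).\end{aligned}$$
By Lemma 2.2,
$$U(\tau)u\ \text{ is }\ O\big(\tau(e+\tau^{1/2})\big)\text{-localized at }\Phi^\tau(z,\sigma).\tag{5.2}$$

**Step 2: a closed itinerary.** Consider the operators
$$B=\operatorname{Op}(b)\,g_1(S_1)\cdots g_m(S_m).$$
Here $b$ runs through a finite partition of unity near $\Omega$, with supports of diameter $O(\tau^2)$. Each $g_j$ runs through a finite partition of unity on $\mathbb R$. Its members have supports of diameter $O(\tau^2)$, except for one supported outside $(-2,2)$. The operators $B$ sum to the identity microlocally near $\Omega$.

Suppose $\chi_hB\chi_h$ is substantial. The exceptional cutoff cannot occur in $B$, since $\|S_jv\|\le(1+o(1))\|v\|$ on the range of $\chi_h$. By Lemma 2.1 and (5.1), all outputs of $\chi_hB\chi_h$ are $O(\tau^2)$-localized at one point of the unit ball bundle of $K$. Call this point the *label* of $B$.

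Insert the partition after each of the $N$ time steps. All operators in the resulting trace have polynomially bounded rank, so negligible errors in norm remain negligible in trace. For some choice of $B_1,\dots,B_N$, therefore,
$$\operatorname{Tr}(\beta_\hbar\mathcal T_N\cdots\mathcal T_1),\qquad\mathcal T_i=\chi_hB_i\chi_hU(\tau),\tag{5.3}$$
is substantial.

Let $(z_i,\sigma^i)$ be the labels, indexed modulo $N$, and put $e_i=(1-|\sigma^i|^2)^{1/2}$. By cyclicity, the operators $\mathcal T_{i+1}\mathcal T_i$ for $1\le i<N$, and $\mathcal T_1\beta_\hbar\mathcal T_N$, are substantial. So (5.2) gives, for every $i$ modulo $N$,
$$\operatorname{dist}\big((z_{i+1},\sigma^{i+1}),\Phi^\tau(z_i,\sigma^i)\big)\le C\tau(e_i+\tau^{1/2}).\tag{5.4}$$
We will prove that
$$\sum_i\tau e_i^2\le C\tau.\tag{5.5}$$

**Step 3: a wave packet.** Fix $\delta\in(0,\frac14)$, to be specified in Step 4. Put
$$r=\hbar^{1/2}\mu^{-\delta},\qquad r'=\hbar^{1/2}\mu^\delta,\qquad\gamma=\mu r.$$
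Since $\mu\le h^{-1-\delta}$, we have $\gamma\le h^{\delta/2}$. Also $r'=\gamma\mu^{2\delta-1}$.

In a chart, for $\rho=(x_\rho,\xi_\rho)$, define
$$u_\rho(x)=\varpi(x)\,r^{-n/2}\varphi\big((x-x_\rho)/r\big)e^{ix\cdot\xi_\rho/\hbar}.$$
Here $\varphi\in C_c^\infty$ has $L^2$ norm one, and the functions $\varpi^2$ form a partition of unity. We use charts in which the density is Lebesgue measure.

The operators $(2\pi\hbar)^{-n}\int\langle\cdot,u_\rho\rangle u_\rho\,d\rho$ sum to the identity over the charts. Centres away from the microsupport of $\beta_\hbar$ contribute negligibly to (5.3). So there is a sequence $\rho\to z_*\in T^*M\setminus 0$ such that
$$\langle\beta_\hbar\mathcal T_N\cdots\mathcal T_1u_\rho,u_\rho\rangle\quad\text{is substantial}.\tag{5.6}$$

After rescaling, $\operatorname{Op}(f)$ acts on the Schwartz profile of $u_\rho$ with symbol $f(x_\rho+rX,\xi_\rho+r'\Xi)+O(\hbar)$. Taylor's formula gives, for every $k$,
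$$\|(\operatorname{Op}(f)-f(\rho))^ku_\rho\|\le C_k\big(|\partial_xf(\rho)|r+|\partial_\xi f(\rho)|r'+r'^2\big)^k.\tag{5.7}$$
The same estimate holds for $\hbar^2\Delta$, with $f=p$.

If $p(\rho)^{1/2}\ge\mu^{2\delta-1}$, the right side for $f=p$ is $O((\gamma p(\rho))^k)$. But $\hbar^2\Delta\le p(\rho)/2$ on the range of $\chi_h$. Then $\chi_hu_\rho$ would be negligible, contrary to (5.6). Hence
$$z_*\in\Sigma,\qquad\operatorname{dist}(\rho,\pi\rho)=O(\mu^{2\delta-1}).$$

Take transverse coordinates $w$ from a fixed finite foliated atlas near $\Omega$, translated so that $w(z_*)=0$. Put $y=w(\pi\rho)$, and define
$$V=\mu^{1-2\delta}(\operatorname{Op}(w\circ\pi)-y),\qquad A=\mu\operatorname{Op}(a),\qquad a=\alpha(y)\cdot(w\circ\pi-y)+q.$$
The observable $A$ and the components of $V$ are slow near $z_*$.

Since $da=\alpha$ at $\pi\rho$, we have $\partial_\xi a(\rho)=O(\mu^{2\delta-1})$. Also $\mu a(\rho)=O(\mu^{4\delta-1})\to0$. By (5.7), the $k$th powers of the components of $V$, and of $A-\mu a(\rho)$, are $O(\gamma^k)$ on $u_\rho$. Thus $V\in\{0\}$ and $A\in\{0\}$ on $u_\rho$.

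**Step 4: propagation around a leaf loop.** Put $v_i=\mathcal T_i\cdots\mathcal T_1u_\rho$. During each time step the wave front set stays in a ball of radius $O(\tau)$, hence in one foliated chart. The transverse coordinates of that chart, composed with $\pi$ and quantized with $\kappa=1$, have speed $o(1)$. Starting from $\operatorname{WF}(u_\rho)=\{z_*\}$, we see inductively that the wave front set stays in a single plaque during each step.

By (5.6), every $\operatorname{WF}(v_i)$ is nonempty and $z_*\in\operatorname{WF}(v_N)$. The successive plaques therefore determine a leaf loop at $z_*$. Its length is at most a constant $C_1$ independent of $N$ and $\delta$. Let $\psi$ be its holonomy. We choose $\delta$ at the outset so that
$$(1-2\delta)(1+\theta)>1,$$
where $\theta$ is given by (Ł) for the length $C_1$.

Continue $w$, and with it $V$ and $A$, along these plaques. Successive determinations agree near $\operatorname{WF}(v_i)$. Along the plaques, the derivatives of the continued coordinates are bounded in terms of $C_1$. The operators $\chi_h$, $B_i$ and $\beta_\hbar$ preserve the localizations of $V$ and $A$, by §2.2.

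The speed of $V$ is $O(\mu^{-2\delta})$, so the relation $V\in\{0\}$ persists.

As $y\to0$, Lemma 4.1(b) shows that $c_a(v)$ converges to $\frac12|v-\Pi v|^2$ on the plaques. By (5.1), the speed of $A$ during the step following $v_i$ is at least $\frac12e_i^2-C\tau$ for $i\ge1$. During the first step it is at least $-C\tau$.

Let $V'$ and $A'$ be the final determinations. Lemma 2.2 gives
$$V'\in\{0\},\qquad A'\ge\tfrac12\sum_{i=1}^{N-1}\tau e_i^2-C\tau\qquad\text{on }\beta_\hbar v_N.\tag{5.8}$$

**Step 5: closing up.** Near $z_*$, the observables $V'$ and $A'$ are obtained from $V$ and $A$ by replacing $w$ with $\psi\circ w$. By (5.7), $V'-\mu^{1-2\delta}(\psi(y)-y)\in\{0\}$ on $u_\rho$. Comparing this with (5.6) and (5.8) gives
$$\psi(y)-y=o(\mu^{2\delta-1}).$$

Write $A'=\mu\operatorname{Op}(a')$. Since $\psi^*\alpha=\alpha$, we have $da'=\alpha+O(|\psi(y)-y|)$ at $\pi\rho$. Hence $\partial_\xi a'(\rho)=O(\mu^{2\delta-1})$. By (Ł) and the choice of $\delta$,
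$$\mu a'(\rho)=\mu\,\alpha(y)\cdot(\psi(y)-y)+\mu q(\rho)\longrightarrow0.$$
Thus (5.7) gives $A'\in\{0\}$ on $u_\rho$. Together with (5.6), (5.8) and $e_N\le1$, this proves (5.5).

By Cauchy–Schwarz, $\sum\tau e_i=O(\tau^{1/2})$. The discrete Gronwall inequality applied to (5.4) shows that the labels follow the orbit of $(z_0,\sigma^0)$ within $O(\tau^{1/2})$. In particular,
$$\operatorname{dist}\big(\Phi^T(z_0,\sigma^0),(z_0,\sigma^0)\big)=O(\tau^{1/2}).$$
Some $e_i^2$ is $O(\tau)$ and $\Phi$ preserves norms, so $|\sigma^0|=1+O(\tau^{1/2})$. Letting $N\to\infty$ and using compactness gives a closed unit-speed leaf geodesic of length $T$. This contradicts $T\in J$. ∎

*End of the proof of Theorem B.* Closedness of $\mathcal L$ was proved in Proposition 4.3. Let $J$ be as in Proposition 5.1, and let $\vartheta$ be supported in $J$. By Proposition 4.3, the set $\mathcal C\subset\{p=1\}$ of points with a period in $J$ is compact. Let $b\in C_c^\infty(T^*M)$ equal $1$ near $\mathcal C$.

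Proposition 5.1 implies that for every $k$ there is $R$ such that
$$|\operatorname{Tr}(\beta_\hbar U(t)\chi_h)|\le h^k\qquad(t\in J,\ \mu\ge R,\ h\le1/R).$$
Only $O(|\log h|)$ such terms of (2.3) matter.

The terms with $\mu<R$ form a compactly microlocalized $h$-pseudodifferential operator. Egorov's theorem shows, as in the usual Poisson relation, that its part microsupported away from $\mathcal C$ contributes negligibly. Since $k$ is arbitrary, (2.7) gives
$$\sum_j\hat\vartheta(\lambda_j-1/h)=\operatorname{Tr}\Big(\operatorname{Op}_h(b)\,\hat\vartheta\big((\sqrt H-1)/h\big)\Big)+O(h^\infty).$$

If $J\cap\mathcal L=\emptyset$, take $b=0$. This proves the Poisson relation. In general, the right side involves only a compact part of phase space, so the standard semiclassical trace formula [Mei] applies to it. In the nondegenerate case $\mathcal C$ consists of finitely many orbits when $J$ is small, and that formula gives (1.1). ∎

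## 6. Proof of Theorem C

Notation in this section is independent of §§2–5. Put $\ell=10^{-5}$. Let $M$ be the product of the circle $\mathbb R_y/\ell\mathbb Z$ with the quotient of $\mathbb R^3_{w,x,z}$ by the maps
$$(w,x,z)\mapsto(w+1,x,z+x),\quad(w,x+1,z),\quad(w,x,z+1).$$
Use Lebesgue measure. For a smooth $1$-periodic function $s$, declare
$$X_1=\partial_w,\qquad X_2=\partial_x+w\partial_z,\qquad X_3=\partial_y+s(w)\partial_z$$
orthonormal. This structure is quasi-contact, with characteristic direction $X_3-s'X_2$. Write $W_s$ for its wave trace.

Let $\mathcal X$ be the set of smooth odd functions $s$, vanishing to infinite order at $0$, such that
$$s(\tfrac12-w)=s(w),\qquad s'\ge0\text{ on }[0,\tfrac14],$$
$$\|s'\|_\infty<10^{-2},\qquad\|s''\|_\infty<1,\qquad s(\tfrac18)>10^{-4}.$$
It is a nonempty relatively open subset of a closed subset of $C^\infty(\mathbb R/\mathbb Z)$, hence a Baire space. We show that a generic $s\in\mathcal X$ has the required properties.

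### 6.1 Closed geodesics

**Lemma 6.1.** *Let $s\in\mathcal X$, or let $s$ be a small constant. Then $\mathcal L_{\rm abn}\cap(\ell,2\ell)=\emptyset$. If a closed normal geodesic has length $t\in(\ell,2\ell)$, then $s$ equals a constant $c$ on the range of $w$, and this range is a nontrivial interval. Moreover, the $z$-momentum $\zeta$ satisfies*
$$t^2-\ell^2=2\ell t\,|c\zeta|.\tag{6.1}$$

*Proof.* A closed horizontal curve of length less than $2\ell$ closes in the variables $(w,x,z)\in\mathbb R^3$. Along a characteristic, $w$ is constant. Closure in $x$ then forces $s'(w)=0$, so the length is $\ell$.

Along a normal geodesic the momenta $\xi,\eta,\zeta$ of $x,y,z$ are constant, and
$$\dot w=p_1,\qquad\dot x=p_2=\xi+w\zeta,\qquad\dot y=p_3=\eta+s\zeta,$$
$$\dot z=wp_2+sp_3,\qquad\dot p_1=-\zeta(p_2+s'p_3).$$
If $\zeta=0$ or $w$ is constant, closure gives $p_1=p_2=0$ and $t\in\ell\mathbb N$. So neither holds. Closure then gives
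$$\int s'p_3=0,\qquad\int(p_2^2+\zeta sp_3)=0,\qquad\int p_3\in\{0,\pm\ell\}.\tag{6.2}$$
If $\int p_3=0$, the second identity becomes $\int(p_2^2+p_3^2)=0$, which makes $w$ constant. Hence $\int p_3=\pm\ell$.

Since $|p_2|\le1$, the range of $w$ has length at most $2/|\zeta|$. So $p_3$ and $\zeta s$ oscillate by at most $1/50$. The mean of $p_3$ exceeds $1/2$ in absolute value, so $p_3$ has constant sign. The second identity in (6.2) then gives $|\zeta s|<3$ along the orbit.

The function $v=\dot w$ has mean zero and satisfies $|\ddot v|\le(2\zeta^2+|\zeta|)|v|$. Wirtinger's inequality gives $(2\pi/t)^2\le2\zeta^2+|\zeta|$, so $|\zeta|\ge1/\ell$. Thus $|s|<3\ell$ along the orbit. For $s\in\mathcal X$ this confines $w$ to within $1/8$ of a point of $\frac12\mathbb Z$, where $s$ is monotone.

The first identity in (6.2) now shows that $s$ equals a constant $c$ along the orbit. Then $|p_3|=\ell/t$, and $(p_1,p_2)$ rotates uniformly. Hence $\int p_2^2=\frac t2(1-\ell^2/t^2)$, and the second identity gives (6.1). ∎

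A generic $s\in\mathcal X$ is constant on no interval. For such $s$ we have $\mathcal L\cap(\ell,2\ell)=\emptyset$.

### 6.2 Constant $s$

Let $s=c$. After the substitution $z\mapsto z-cy$, the universal cover is the product of the Heisenberg group and a line. One turn in $y$ shifts $z$ by $-c\ell$.

By the Mehler–Gaveau formula [Ga], the heat kernel at time $\tau$ from the origin to $(0,0,z,y)$ is
$$\frac{e^{-y^2/4\tau}}{\sqrt{4\pi\tau}}\cdot\frac1{16\tau^2\cosh^2(\pi z/2\tau)}.$$
For $z\ne0$ this equals
$$\frac1{\sqrt{4\pi\tau}}\cdot\frac1{4\tau^2}\sum_{k\ge1}(-1)^{k-1}k\,e^{-(y^2+4\pi k|z|)/4\tau}.$$
We have $e^{-\tau\Delta}=(4\pi\tau)^{-1/2}\int e^{-t^2/4\tau}\cos(t\sqrt\Delta)\,dt$. By uniqueness of Laplace transforms, the wave kernel for $z\neq 0$ is a sum of nonzero multiples of $|t|\,\delta''(t^2-y^2-4\pi k|z|)$. For $z=0$ it is singular only at $|t|=|y|$.

By finite propagation speed, only zero or one turn in $y$ contributes to the trace for $|t|<2\ell$. So $W_0$ is smooth on $(\ell,2\ell)$. For small $c>0$, the distribution $W_c$ on this interval is a smooth function plus distributions of order exactly two at the points
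$$t_k=\sqrt{\ell^2+4\pi k\ell c}.$$
The gaps between these points tend to zero with $c$.

### 6.3 The singularities persist

Fix a nonzero $\vartheta\in C_c^\infty(\ell,2\ell)$, and put
$$I_s(\lambda)=\int\vartheta(t)e^{i\lambda t}W_s(t)\,dt=\operatorname{Tr}f_\lambda(\sqrt\Delta),$$
where $f_\lambda(r)=\int\vartheta(t)e^{i\lambda t}\cos(tr)\,dt$. For fixed $\lambda$, this is continuous in $s$, by the uniform subelliptic estimate. Hence
$$\mathcal X_{\vartheta,N}=\{s\in\mathcal X:|I_s(\lambda)|\le N\text{ for all }\lambda\ge1\}$$
is closed. We show that it has empty interior.

By flatness at $0$, any element of $\mathcal X$ can be approximated by an $s_0\in\mathcal X$ which vanishes on $[0,10d]$ and has $s_0'>0$ on $(10d,\frac14)$, for some small $d>0$. Fix such $s_0$ and $d$.

Take a smooth bump of integral one which is positive on $(4d,5d)$ and zero elsewhere. Define $s_1$ by adding $c$ times this bump to $s_0'$ on $[0,\frac14]$ and extending by the symmetries. Define $s_2$ in the same way, with the bump translated to $(3d,4d)$. Both functions tend to $s_0$ as $c\to0$. We claim that, for small fixed $c>0$,
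$$I_{s_2}(\lambda)-I_{s_1}(\lambda)=4d\,\big(I_c(\lambda)-I_0(\lambda)\big)+O(\lambda^{-\infty}).\tag{6.3}$$

Put $R=10/d$. Split each of the four traces by an even smooth cutoff in the $z$-frequency, equal to $1$ for $|\zeta|\le R\lambda$ and to $0$ for $|\zeta|\ge2R\lambda$.

*Low frequencies.* On any interval where one of the four functions is constant, its value is $0$ or $\pm c$. By (6.1), for small $c$ there is no orbit with period in $\operatorname{supp}\vartheta$ in the compact invariant set $\{p=1,\ |\zeta|\le2R\}$. The low-frequency parts are therefore $O(\lambda^{-\infty})$, by Egorov's theorem.

*High frequencies.* By finite propagation speed, we can compute the diagonal of $f_\lambda(\sqrt\Delta)$ on the cover where $w$ and $x$ range over $\mathbb R$. Apply Fourier analysis in $x,y,z$, put $w_0=-\xi/\zeta$, and use periodicity in $w$. The mode $\zeta\in2\pi\mathbb Z\setminus0$ contributes
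$$\frac{|\zeta|}{2\pi}\int_0^1Z_s(w_0)\,dw_0,\qquad Z_s(w_0)=\sum_{\eta\in2\pi\mathbb Z/\ell}\operatorname{Tr}f_\lambda(\sqrt L),$$
where
$$L=-\partial_w^2+\zeta^2(w-w_0)^2+(\eta+\zeta s(w))^2\quad\text{on }L^2(\mathbb R).$$

Let $|\zeta|\ge R\lambda$. The eigenvalues above $\zeta^2d^2/16$ contribute $O(|\zeta|^{-\infty})$, because $f_\lambda(r)$ decays rapidly for $r\ge2\lambda$. There are polynomially many eigenvalues below $\zeta^2d^2/8$, counting all $\eta$. By Agmon's estimate, their eigenfunctions are exponentially small in $|\zeta|$ outside $|w-w_0|\le3d/4$.

By min–max, $Z_s(w_0)$ therefore depends, up to $O(|\zeta|^{-\infty})$, only on the restriction of $s(w_0+\cdot)$ to $[-d,d]$.

The function $s_2$ is obtained from $s_1$ by translating four transitions by $d$, one on each side of $0$ and of $\frac12$. Each translation replaces a length $d$ of the value $0$ by the value $\pm c$. Since $Z_{-c}=Z_c$,
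$$\int_0^1(Z_{s_2}-Z_{s_1})\,dw_0=4d\,(Z_c-Z_0)+O(|\zeta|^{-\infty}).$$
Summing over $\zeta$ proves (6.3).

For small $c$ we have $\vartheta(t_k)\ne0$ for some $k$. By §6.2, $I_c-I_0$ is then unbounded. So $s_1$ and $s_2$ cannot both belong to $\mathcal X_{\vartheta,N}$, and this set has empty interior.

Finally, choose countably many $\vartheta$ so that every open subinterval of $(\ell,2\ell)$ contains the support of one of them. By Baire's theorem there is an $s\in\mathcal X$ which is constant on no interval and belongs to none of the sets $\mathcal X_{\vartheta,N}$. Its wave trace is smooth on no subinterval of $(\ell,2\ell)$. By Lemma 6.1, $\mathcal L\cap(\ell,2\ell)=\emptyset$. ∎
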